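\documentclass[11pt]{scrartcl}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\E{\mathbb{E}}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cR{\mathcal{R}}
\def\ph{\varphi}\def\eps{\varepsilon}\def\ii{\mathbf{i}}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Near-critical dimers and the Coleman correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
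\maketitle

\begin{abstract}
We study near-critical dimers on the square lattice with a two-body interaction of strength $g$, whose range is long compared with the mesh and short compared with the correlation length. This is a regularisation of the massive Thirring model. We prove that (a) for $g=0$ the height function converges to the sine-Gordon field at the free fermion point, for an \emph{arbitrary} smooth, compactly supported vector field; (b) for \emph{every} $g>-\pi/2$ it converges to the sine-Gordon field with $\beta=4\pi/(1+g/\pi)$; and (c) the generating functions of currents and mass terms of the two theories coincide, the identity for currents extending to infinite volume. This establishes Coleman's correspondence, in this regularisation, over the whole range $0<\beta<8\pi$ and with no smallness assumption. The main tool is an ultraviolet stability estimate for sine-Gordon models whose stiffness varies with the scale.
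\end{abstract}

\tableofcontents

\section{Introduction}

Coleman \cite{Coleman} argued in 1975 that two planar quantum field theories, one fermionic and one bosonic, are the same. They are the massive Thirring model and the sine-Gordon model, with formal actions
$$
\int \bar\psi(\gamma\cdot\partial+m)\psi+\frac g2\,|j|^2
\qquad\text{and}\qquad
\int \frac12|\nabla\phi|^2-2\lambda\cos(\sqrt\beta\phi),
$$
where $j=\bar\psi\gamma\psi$ is the current. In his dictionary $j$ is a multiple of the rotated gradient of $\phi$, the mass term $\bar\psi\psi$ is a multiple of $\cos(\sqrt\beta\phi)$, and
\begin{equation}\label{eq:coleman}
\frac{4\pi}{\beta}=1+\frac g\pi .
\end{equation}
The correspondence is predicted for all $g>-\pi/2$, that is, for $0<\beta<8\pi$.

Rigorous versions are known in a few cases. Fr\"ohlich and Seiler \cite{FS} treated $\beta<4\pi$ in the presence of an additional interaction which gives the boson an explicit mass. The free fermion point $g=0$, $\beta=4\pi$ was treated by Dimock \cite{Dimock}, and in infinite volume by Bauerschmidt and Webb \cite{BW}. Benfatto, Falco and Mastropietro \cite{BFM} treated small $g$, with the mass term confined to a finite volume. In general the correspondence is still regarded as a conjecture, see e.g.\ \cite{GP}.

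Dimers give a probabilistic meaning to the fermionic side. Berestycki and Haunschmid-Sibitz \cite{BHS} studied the near-critical dimer model of Chhita \cite{Chhita}, with weights governed by a vector field. Guided by Coleman's dictionary, they conjectured that its height function converges to a sine-Gordon field with $\beta=4\pi$. Berestycki, Mason and Rey \cite{BMR} proved this in Temperleyan domains for a class of gradients of log-convex potentials, the limit being identified through \cite{PVW}. All of this concerns $g=0$.

\medskip In this paper we leave the free fermion point. We have three aims.
\begin{itemize}
\item First, we prove convergence at $g=0$, in the plane, without assuming that the vector field is a gradient or satisfies any convexity condition.
\item Second, we add the Thirring interaction to the dimer model, and show that every sine-Gordon field with $0<\beta<8\pi$ arises as a scaling limit.
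\item Finally, we show that the generating functions of the two theories agree.
\end{itemize}

\subsection{Near-critical dimer model.}

Identify $\Z^2$ with a subset of $\C$, and call $x$ black if $x_1+x_2$ is even and white otherwise. Write edges as $e=(w,b)$, with $w$ white and $b$ black. Let $\P_0$ be the Gibbs measure of maximal entropy on dimer coverings, and let $1_e$ be the indicator that $e$ is a dimer. Fix a mesh size $\delta>0$. The value of a function on $\C$ at an edge means its value at $\delta(w+b)/2$.

Given a vector field $\alpha\in C_c^\infty(\C;\C)$, set
\begin{equation}\label{eq:M}
M_\delta(\alpha)=\delta\sum_{e=(w,b)}(-1)^{b_1}\la\alpha(e),w-b\ra\,1_e,
\qquad d\P^\delta_\alpha\propto e^{M_\delta(\alpha)}\,d\P_0 .
\end{equation}
Where $\alpha$ is constant the edge weights are doubly periodic. In \cite{BHS} only one of the two classes of black vertices carries a drift. For gradient fields the two conventions are gauge equivalent to leading order, up to a factor $2$ in $\alpha$.

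The height function $h$ increases by $1_e-1/4$ when we cross $e$ with $b$ on our left. We write $\theta^\delta=2\pi h$, and test its gradient against a vector field $X$ by
\begin{equation}\label{eq:J}
(\nabla\theta^\delta,X)=J_\delta(2\pi\ii X),\qquad
J_\delta(A)=\delta\sum_{e=(w,b)}\la A(e),b-w\ra\,(1_e-\tfrac14).
\end{equation}
In Kasteleyn's fermionic representation $1_e$ is bilinear in the fermions. We will see in Proposition \ref{P:det} that $J_\delta$ is the current and $M_\delta$ the mass term.

\subsection{Sine-Gordon model.}

Let $\theta$ be the whole-plane Gaussian free field with covariance $2\log(1/|x-y|)$. Its additive constant is taken uniform modulo $2\pi$ and independent of $\nabla\theta$. For $\beta>0$ set $\nu=\beta/4\pi$, and let $\theta^\beta$ be defined in the same way with the covariance multiplied by $\nu$. It plays the role of $\sqrt\beta\phi$.

Fix a smooth radial function $\rho$ of integral one, supported in $B(0,1/2)$, whose Fourier transform $\hat\rho$ is nonnegative and nonincreasing in $|k|$. (For instance, take $\hat\rho(k)\propto\int_{|k|}^\infty\hat\rho_0(r)^2r\,dr$ with $\rho_0$ smooth, real, radial and supported in $B(0,1/4)$.) Let $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and $\theta_\eps=\rho_\eps*\theta$. There is a constant $\kappa>0$ such that
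\begin{equation}\label{eq:kappa}
\eps^{-2}\,\E\, e^{\ii(\theta_\eps(x)-\theta_\eps(y))}=\kappa^2|x-y|^{-2}\qquad\text{for }|x-y|\ge\eps .
\end{equation}
For $\lambda\in C_c^\infty(\C)$ with $\lambda\ge0$, and a vector field $X\in C^\infty_c$, define
\begin{equation}\label{eq:ZSG}
Z^{\rm SG}_\eps(\lambda,X)=\E\exp\Big(2\eps^{-\nu}\int\lambda\cos\theta^\beta_\eps+(\nabla\theta^\beta_\eps,X)\Big).
\end{equation}
The \textbf{sine-Gordon law} $\P^{\rm SG}_{\beta,\lambda}$ is the law of the gradient field whose Laplace transform is the limit of $Z_\eps^{\rm SG}(\lambda,X)/Z_\eps^{\rm SG}(\lambda,0)$ as $\eps\to0$. We will see that this limit exists for $\beta<8\pi$.

\subsection{Thirring interaction.}

Fix $g>-\pi/2$, and let $\beta$ be given by \eqref{eq:coleman}. We regularise the current--current interaction by smearing the current over a distance $\ell\in(0,1)$. Let $\eta$ be the Schwartz function of integral one defined by
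\begin{equation}\label{eq:eta}
\hat\eta=\hat\rho\,\Big(\frac{\nu}{1+(\nu-1)\hat\rho^2}\Big)^{1/2},
\qquad\text{so that}\qquad
\frac1{1+(g/\pi)\hat\eta^2}=1+(\nu-1)\hat\rho^2 .
\end{equation}
This shape is chosen because it makes the screened interaction simple. Set $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$ and
$$
H_{\ell,R}(\theta)=\frac1{4\pi^2}\int_{B(0,R)}|\eta_\ell*\nabla\theta|^2 .
$$
Thus $H_{\ell,R}(\theta^\delta)$ is a two-body interaction between dimers, quartic in the fermions. With the renormalised mass $m_\ell=2\pi\kappa\,\ell^{1-\nu}$, define
\begin{equation}\label{eq:Zdim}
Z^{\rm dim}(\lambda,X)=\E_0\exp\Big(M_\delta(m_\ell\lambda)-\frac g2\big(H_{\ell,R}(\theta^\delta)\wedge L\big)+(\nabla\theta^\delta,X)\Big).
\end{equation}
For $X=0$ the integrand, once normalised, defines the \textbf{interacting near-critical dimer model}. The cutoffs $L$ and $R$ will be sent to infinity.

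\subsection{Main results}

We begin at the free fermion point. Let $\P^\eps_\alpha$ be the law of $\theta$ reweighted by
\begin{equation}\label{eq:SG4pi}
\exp\Big(\frac1{\pi\kappa\eps}\int\re\big(\alpha\, e^{\ii\theta_\eps}\big)\Big).
\end{equation}

\begin{thm}\label{T:free}
Let $\alpha\in C_c^\infty(\C;\C)$ be arbitrary. The law of $\nabla\theta^\delta$ under $\P^\delta_\alpha$ as $\delta\to0$, and the law of $\nabla\theta$ under $\P^\eps_\alpha$ as $\eps\to0$, converge to the same limit $\P_\alpha$. The Laplace transforms converge as well.
\end{thm}

Up to conventions, this is the whole-plane form of the conjecture of \cite{BHS}.

Our main result also involves the mass terms. For $\beta\ge4\pi$ these have infinite variance, so they are inserted with disjoint supports. Let $k\ge0$, and let $\zeta_1,\dots,\zeta_k\in C_c^\infty(\C)$ have disjoint supports and satisfy $\lambda+\zeta_j\ge0$. To any of our partition functions $Z$ we associate the \textbf{generating function}
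\begin{equation}\label{eq:G}
\cG=\frac{Z(\lambda+\zeta_1+\dots+\zeta_k,X)\;Z(\lambda,0)^{k-1}}{\prod_{j=1}^kZ(\lambda+\zeta_j,0)} .
\end{equation}
This is the joint Laplace transform of the current and of $k$ mass terms, divided by the Laplace transforms of the individual mass terms.

\begin{thm}[Coleman correspondence]\label{T:coleman}
Let $g>-\pi/2$ and $\beta=4\pi/(1+g/\pi)$. For all $\lambda,\zeta_1,\dots,\zeta_k,X$ as above, the limits
$$
\cG^{\rm Th}_\ell=\lim_{R\to\infty}\lim_{L\to\infty}\lim_{\delta\to0}\cG^{\rm dim},
\qquad \cG^{\rm SG}=\lim_{\eps\to0}\cG^{\rm SG}_\eps
$$
exist in $(0,\infty)$. Moreover there is $\sigma=\sigma(g)>0$ such that, as $\ell\to0$,
$$
\cG^{\rm Th}_\ell=\cG^{\rm SG}+O(\ell^\sigma).
$$
In particular, in this limit the gradient of the height function of the interacting near-critical dimer model converges to $\P^{\rm SG}_{\beta,\lambda}$, in law and in the sense of moments.
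\end{thm}

Here $\cG_\ell^{\rm Th}$ is the generating function of the continuum massive Thirring model with interaction range $\ell$. The theorem says that this last cutoff can be removed after the single renormalisation $m_\ell\propto\ell^{1-\nu}$, and it identifies the limit. The support of the mass can then be taken to be the whole plane.

\begin{cor}\label{C:plane}
Let $g>-\pi/2$ and $\lambda_0>0$. Suppose that $0\le\lambda_n\le\lambda_0$ and $\lambda_n=\lambda_0$ on $B(0,n)$. Then $\P^{\rm SG}_{\beta,\lambda_n}$ converges to a Euclidean invariant law which does not depend on the sequence. One can choose $n,\ell,R,L$ as functions of $\delta$ so that the gradient of the height function of the interacting near-critical dimer model converges to this law as $\delta\to0$.
\end{cor}

\subsection{Ideas of the proof}

Theorem \ref{T:free} comes from writing the Laplace transform of the height function as a Dirac determinant. Studying height functions through families of Cauchy--Riemann operators is the idea of Dub\'edat \cite{Dubedat}. The determinant is then bosonised using the Mayer expansion of Brydges and Kennedy \cite{BK}, much as in \cite{BW}.

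After bosonisation the Thirring interaction is Gaussian, as in the solution of the Luttinger model by Mattis and Lieb \cite{ML}. It produces a sine-Gordon model with parameter $4\pi$ at scales below $\ell$ and $\beta$ at scales above $\ell$. We must show that the scales below $\ell$ are forgotten as $\ell\to0$, even though the number of divergent terms in perturbation theory grows without bound as $\beta\uparrow8\pi$. This is Proposition \ref{P:stability}.

The existence of the sine-Gordon model for $\beta<8\pi$ is not new: see \cite{NRS,DH,BRV}, and also \cite{Meyer}. What we need is an estimate which is uniform over scale-dependent values of $\beta$, and we give a self-contained proof. We compare two cutoffs of the same order $\eps$, following the flow only up to a scale $\eps^\gamma$. Over this window large fields can simply be discarded, by the Gaussian domination inequality of \cite{FP}. The martingale form of the flow is borrowed from \cite{LRV}. Controlling the remainder of a finite expansion by a correlation inequality is in the spirit of \cite{BFS}.

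\subsection{Comments and open problems}

\begin{enumerate}
\item The order of limits is part of the statement. The mesh is removed before the range of the interaction, so $\ell/\delta\to\infty$. We prove nothing about interactions of bounded range on the lattice, such as those of \cite{GMT}, for which \eqref{eq:coleman} should be replaced by a non-universal relation.
\item Like Coleman's statement, ours concerns the sector of charge zero. We do not construct the fermion fields themselves.
\item We work in the plane. It would be interesting to obtain Theorem \ref{T:coleman} in Temperleyan domains, and to find the limit of the branches of the Temperleyan tree. For $g=0$ and a constant drift they converge to massive SLE$_2$ \cite{BHS}.
\end{enumerate}

\subsection{Notation and scaling}

Throughout, $D$ is a disc containing the $1$-neighbourhood of the supports of $\alpha$, $\lambda$ and the $\zeta_j$. Convergence in law takes place in a space $\cH=\{T:(1+|x|^2)^{-s}T\in H^{-s}\}$ with $s$ large. Tightness in $\cH$ follows from a bound on the second moment of $(\nabla\theta,X)$ which is uniform over $X$ with $\|X\|_{C^2}\le1$ supported in a unit ball. Note that $H_{\ell,R}$ is continuous on $\cH$.

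For $X\in C_c^\infty$ let $f_X=4\pi\Delta^{-1}\dv X$. Then $\Cov(\theta(x),(\nabla\theta,X))=f_X(x)$ up to an additive constant, and $\Var(\nabla\theta,X)=\|\nabla f_X\|_2^2/4\pi$.

Define a kernel $c$ by $\hat c(k)=-4\pi(\hat\rho^2)'(|k|)/|k|$, and set
$$
C_{r,t}(z)=\int_r^tc(z/u)\,\frac{du}u .
$$
The kernel $c$ is smooth, positive definite and supported in the unit disc, and $c(0)=2$. The covariance of $\theta_\eps$, on test functions of mean zero, is $C_{\eps,\infty}$.

\paragraph{Organisation of the paper.} Section \ref{S:dirac} relates dimers to Dirac determinants. In Section \ref{S:boson} we bosonise these determinants and prove Theorem \ref{T:free}. Section \ref{S:stability}, which can be read independently, contains the stability estimate. Theorem \ref{T:coleman} and Corollary \ref{C:plane} are proved in Section \ref{S:proof}.

\section{Dimers and Dirac determinants}\label{S:dirac}

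\subsection{Convergence of the determinant}

Let $K(w,b)=b-w$ for neighbours $w$ and $b$. We use three standard facts \cite{Ken97,Ken00,dT}. First, $\P_0$ is determinantal:
$$
\E_0[1_{e_1}\cdots1_{e_n}]=\det\big(K(w_i,b_i)K^{-1}(b_i,w_j)\big)_{i,j}
$$
for distinct edges $e_i=(w_i,b_i)$. Second,
\begin{equation}\label{eq:Kinv}
K^{-1}(b,w)=S_1(b-w)-(-1)^{b_1+w_1}S_2(b-w)+O(|b-w|^{-2}),
\end{equation}
where $S_1(z)=1/(2\pi z)$ and $S_2=\overline{S_1}$. Third, the height function converges to the free field, and
\begin{equation}\label{eq:var}
\Var_0(\nabla\theta^\delta,X)\to\|\nabla f_X\|_2^2/4\pi .
\end{equation}
The variance in \eqref{eq:var} is bounded by $C\|X\|_{C^1}^2$ if $X$ is supported in a unit ball.

The kernel $S={\rm diag}(S_1,S_2)$ inverts the Dirac operator ${\rm diag}(2\bar\partial,2\partial)$. Set
$$
W_\alpha=-\begin{pmatrix}0&\alpha\\ \bar\alpha&0\end{pmatrix},\qquad
W^A=\begin{pmatrix}A&0\\0&\bar A\end{pmatrix}.
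$$
If $W$ is bounded with compact support and $n\ge3$, the cyclic integral $\Tr(SW)^n$ converges absolutely and is at most $(C\|W\|_\infty)^n$. The regularised determinant
$$
\cD(W)={\det}_3(1+SW),\qquad \log\cD(W)=\sum_{n\ge3}\frac{(-1)^{n-1}}n\Tr(SW)^n\quad\text{for small }W,
$$
is an entire function of $W$, by the Schatten bound in Step 3 below.

\begin{prop}\label{P:det}
Let $\alpha,A\in C_c^\infty(\C;\C)$, $M=M_\delta(\alpha)$ and $J=J_\delta(A)$. As $\delta\to0$,
$$
\E_0\,e^{M+J}=\exp\Big(\E_0M+\tfrac12\Var_0M+\tfrac12\Var_0J\Big)\Big(\cD(W_\alpha+W^A)+o(1)\Big).
$$
For fixed $\alpha$, the last factor is bounded uniformly in $\delta$ and in $A$ supported in a unit ball with $\|A\|_{C^1}\le1$.
\end{prop}

\begin{proof}
Let $\omega_e=O(\delta)$ be the coefficient of $1_e$ in $M+J$. Put $U(w,b)=K(w,b)(e^{\omega_e}-1)$ and $Y=K^{-1}U$. We restrict $Y$ to the finitely many black vertices which meet the support of $\omega$. Expanding the product over edges gives
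$$
\E_0\,e^{\sum\omega_e1_e}=\det(1+Y)=\exp\big(\Tr Y-\tfrac12\Tr Y^2\big)\,{\det}_3(1+Y).
$$

\emph{Step 1: the first two traces.} There are $O(\delta^{-2})$ edges in the support, and $|K^{-1}(b,w)|\le C/|b-w|$. Expanding $e^{\omega_e}-1$ to second order therefore gives
$$
\Tr Y-\tfrac12\Tr Y^2=\E_0\sum\omega_e1_e+\tfrac12\Var_0(M+J)+O(\delta\log\delta^{-1}).
$$
The same bounds give $|\Cov_0(M,J)|\le C\|\alpha\|_\infty\|A\|_\infty\log\delta^{-1}$. Translation by $(1,1)$ preserves $\P_0$ and the colours, and changes the sign of $(-1)^{b_1}$. So the covariance changes sign when $\alpha$ and $A$ are both translated by $\delta(1+\ii)$. This translation changes them by $O(\delta)$ in supremum norm, whence $\Cov_0(M,J)=O(\delta\log\delta^{-1})$.

\emph{Step 2: the higher traces.} For $n\ge3$, $\Tr Y^n$ is a Riemann sum dominated by the integrable function $C\prod_j|x_j-x_{j+1}|^{-1}$ on a bounded set. We may thus replace $K^{-1}(b,w)$ by the main term of \eqref{eq:Kinv}. This term is $\sum_ju_j(b)S_j(b-w)u_j'(w)$, with
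$$
u_1=u_1'=1,\qquad u_2(b)=(-1)^{b_1},\qquad u_2'(w)=-(-1)^{w_1}.
$$
White vertices have density $1/2$, and periodic factors may be replaced by their averages. Hence $\Tr Y^n\to\Tr(SW)^n$, where $W_{jl}$ is the limit of the local average over $w$ of
$$
\frac1{2\delta}\sum_{b\sim w}u_j'(w)\,(b-w)\,\omega_{(w,b)}\,u_l(b).
$$
For $v\in\{\pm1,\pm\ii\}$ we have $-(-1)^{v_1}v=\bar v$. Also $\sum_vv\la A,v\ra=2A$. These two identities give $W=W_\alpha+W^A$.

\emph{Step 3: a uniform bound.} The entries of $Y^*Y$ are at most $C\delta^2(1+|\log(\delta+\delta|b-b'|)|)$. Hence the Schatten norm $\|Y\|_4$ is bounded. Now ${\det}_3(1+zY)={\det}_4(1+zY)\exp(z^3\Tr Y^3/3)$, and $|{\det}_4(1+zY)|\le\exp(C|z|^4\|Y\|_4^4)$ by \cite[Chapter 9]{Simon}. So the entire functions $z\mapsto{\det}_3(1+zY)$ are locally uniformly bounded. Their Taylor coefficients converge by Step 2, so they converge at $z=1$. All the bounds are uniform in $A$ as claimed.
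\end{proof}

\subsection{Chiral rotation}

The next identity moves the source from the current to the phase of the mass.

\begin{prop}\label{P:chiral}
Let $A=2\pi\ii X$ and $f=f_X$. Then $\cD(W_\alpha+W^A)=\cD(W_{\alpha e^{\ii f}})\,e^{Q(\alpha,f)}$, where
$$
Q(\alpha,f)=\iint\frac{\alpha(y)\bar\alpha(x)\,\big(e^{\ii(f(y)-f(x))}-1\big)}{4\pi^2|x-y|^2}\,dx\,dy .
$$
\end{prop}

\begin{proof}
Multiply $\alpha$ and $X$ by two real parameters. Both sides are analytic in these, so we may assume that $\alpha$ and $X$ are small. Expand $\log\cD(W_\alpha+W^A)$ into cyclic words in $W_\alpha$ and $W^A$. The expansion converges absolutely.

The words containing only $W^A$ contribute zero. Indeed, for $n\ge3$ the sum of $\prod_j(x_j-x_{j+1})^{-1}$ over all cyclic orders vanishes, because inserting $x_n$ into each gap of a cycle on the other points gives a telescoping sum.

Next, consider the words containing $W_\alpha$ exactly $k\ge1$ times. They add up to
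$$
\frac{(-1)^{k-1}}k\Tr(S^AW_\alpha)^k,\qquad S^A=\sum_{j\ge0}(-SW^A)^jS,
$$
with words of length at most two omitted. They vanish for odd $k$, since $W_\alpha$ is off-diagonal.

Let $\chi=S_1*A$, so that $2\bar\partial\chi=A$ and $2\im\chi=f$. The kernel $e^{-\chi(x)}S_1(x-y)e^{\chi(y)}$ inverts $2\bar\partial+A$ and vanishes at infinity, so by Liouville's theorem it equals $S_1^A$. Also $S_2^A=\overline{S_1^A}$. Therefore replacing $S$ by $S^A$ amounts to replacing $\alpha$ by $\alpha e^{\chi-\bar\chi}=\alpha e^{\ii f}$. The terms with $k\ge4$ give $\log\cD(W_{\alpha e^{\ii f}})$. The term $k=2$, with the word of length two omitted, gives $Q(\alpha,f)$.
\end{proof}

\section{Bosonisation; proof of Theorem \ref{T:free}}\label{S:boson}

\subsection{Integrating out the small scales}

For bounded complex functions $\zeta=(\zeta^+,\zeta^-)$ supported in $D$, let
$$
V^\eps(\ph)=\eps^{-1}\int\zeta^+e^{\ii\ph}+\zeta^-e^{-\ii\ph} .
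$$
Let $\psi_{\eps,t}$ be the Gaussian field with covariance $C_{\eps,t}$, and define
$$
E_{\eps,t}(\zeta)=t^{-2}\iint\zeta^+(x)\zeta^-(y)\big(e^{C_{\eps,t}(x-y)}-1\big)\,dx\,dy .
$$
This diverges as $\eps\to0$, but involves only points with $|x-y|\le t$.

\begin{lem}\label{L:mayer}
There is $t_0>0$ such that if $t\|\zeta\|_\infty\le t_0$ and $\eps<t$, then for all real $\ph\in C^1(D)$,
$$
\E\,e^{V^\eps(\ph+\psi_{\eps,t})}=\exp\big(E_{\eps,t}(\zeta)+U_t^\eps(\ph)\big),\qquad |U^\eps_t(\ph)|\le C(1+\|\nabla\ph\|_\infty),
$$
with $C$ independent of $\eps$. As $\eps\to0$, $U_t^\eps$ converges to a continuous function $U_t$ of $\ph$, uniformly in $\zeta$ and on bounded subsets of $C^1(D)$.
\end{lem}

\begin{proof}
Write $\xi=(x_j,q_j)_{j\le n}$ for a configuration of charges $q_j=\pm1$. The cumulant expansion of the logarithm of the left hand side is
$$
\sum_{n\ge1}\frac1{n!}\int \mathsf u_t(\xi)\prod_{j=1}^n\zeta^{q_j}(x_j)e^{\ii q_j\ph(x_j)}\,d\xi .
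$$
Here $\mathsf u_t=1/t$ for $n=1$, and $\mathsf u_t=t^{-2}(e^{-q_1q_2C_{\eps,t}(x_1-x_2)}-1)$ for $n=2$. Differentiating the Gaussian convolution in $t$ gives, for $n\ge2$, the recursion of \cite{BK}:
$$
\mathsf u_t(\xi)=-\frac12\int_\eps^t e^{-\frac12\sum_{i,j}q_iq_jC_{r,t}(x_i-x_j)}\sum_{I}\mathsf u_r(\xi_I)\,\mathsf u_r(\xi_{I^c})\sum_{i\in I,\,j\notin I}q_iq_j\,c\Big(\frac{x_i-x_j}r\Big)\frac{dr}r ,
$$
where $I$ runs over the nonempty proper subsets of $\{1,\dots,n\}$. The exponential is at most one.

For $n\ne2$, let $b_n(t)$ be the integral of $|\mathsf u_t|$ over all charges but one, maximised over that one. For a pair of equal charges the same integral is bounded by a constant. For a neutral pair at relative position $z$ we have $|\mathsf u_r|\le C|z|^{-2}1_{|z|\le r}$, which is not integrable. However, when such a pair occurs as $\xi_I$ or $\xi_{I^c}$, the last sum in the recursion is a difference of values of $c$, and so gains a factor $|z|/r$. If both are neutral pairs it is a second difference, and gains both factors. Since $\int|\mathsf u_r|\,|z|/r\,dz\le C$, we obtain for $n\ge3$
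$$
b_n(t)\le \frac C2\int_0^t\sum_{k=1}^{n-1}\binom nk k(n-k)\,b_k(r)\,b_{n-k}(r)\,r\,dr ,
$$
with $b_2$ a constant. Using $\sum_k\binom nkk^{k-1}(n-k)^{n-k-1}=2(n-1)n^{n-2}$, induction gives
$$
b_n(t)\le n^{n-2}B^{n-1}t^{n-2}
$$
for a constant $B$. So the series converges when $t\|\zeta\|_\infty$ is small. Its exponential equals the left hand side, since both are analytic in $\zeta$ with the same Taylor series.

After subtracting $E_{\eps,t}$, the neutral term of order two contains the factor $e^{\ii(\ph(x_1)-\ph(x_2))}-1$, so it is $O(\|\nabla\ph\|_\infty)$. The other terms have a bounded sum. Finally, by induction on $n$ and dominated convergence in the recursion, the kernels with $n\ge3$ converge in $L^1$ as $\eps\to0$. The kernels with $n=2$ converge pointwise and obey the above bounds. The lemma follows.
\end{proof}

\subsection{Identification of the limit}

Take $\zeta^+=\alpha/2\pi\kappa$ and $\zeta^-=\overline{\zeta^+}$, so that $e^{V^\eps(\theta_\eps)}$ is the weight \eqref{eq:SG4pi}. Let $Z^\eps(\alpha)$ be its expectation. The term of order two in $Z^\eps(\alpha)$ is
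$$
Q_\eps(\alpha)=\iint\frac{\alpha(y)\bar\alpha(x)}{4\pi^2\kappa^2\eps^2}\;\E\,e^{\ii(\theta_\eps(y)-\theta_\eps(x))}\,dx\,dy .
$$

\begin{prop}\label{P:boson}
As $\eps\to0$, $e^{-Q_\eps(\alpha)}Z^\eps(\alpha)\to\cD(W_\alpha)$, uniformly on bounded sets of $\alpha$ supported in $D$. Moreover $\cD(W_\alpha)>0$.
\end{prop}

\begin{proof}
In law, $\theta_\eps$ is the sum of independent copies of $\theta_t$ and $\psi_{\eps,t}$. So for small $t$, Lemma \ref{L:mayer} gives
$$
Z^\eps=e^{E_{\eps,t}}\,\E\,e^{U^\eps_t(\theta_t)} .
$$
The kernel of $Q_\eps-E_{\eps,t}$ is bounded and converges pointwise. Hence $e^{-Q_\eps}Z^\eps$ converges locally uniformly, even for arbitrary complex $\zeta^\pm$. The limit is entire in $\zeta$, and is positive when $\zeta^-=\overline{\zeta^+}$.

The logarithm of the limit has no terms of order one or two. By the proof of Lemma \ref{L:mayer}, its term of order $n\ge3$ is a multilinear form with an integrable kernel. It is therefore determined by test functions with disjoint supports. For these, the kernel is the truncated version of the limiting correlations at distinct points. By \eqref{eq:kappa} and Cauchy's determinant formula, these correlations vanish for non-neutral configurations, and otherwise are given by
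$$
\E\prod_{j=1}^m\frac{e^{\ii\theta_\eps(y_j)}}{\kappa\eps}\,\frac{e^{-\ii\theta_\eps(x_j)}}{\kappa\eps}\;\longrightarrow\;\Big|\det\Big(\frac1{x_i-y_j}\Big)_{i,j\le m}\Big|^2 .
$$
Multiplied by $\prod_j\alpha(y_j)\bar\alpha(x_j)/4\pi^2$, these are exactly the determinants in the Fredholm expansion of $\det(1+SW_\alpha)$, with the diagonal of $S$ set to zero. Their truncated versions are the sums over cycles. So the term of order $n$ is $(-1)^{n-1}\Tr(SW_\alpha)^n/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:free}]
Let $f=f_X$. By Propositions \ref{P:det} and \ref{P:chiral}, \eqref{eq:var} and the positivity of $\cD(W_\alpha)$,
\begin{equation}\label{eq:laplace}
\E^\delta_\alpha\,e^{(\nabla\theta^\delta,X)}\longrightarrow e^{\|\nabla f\|_2^2/8\pi}\;e^{Q(\alpha,f)}\;\frac{\cD(W_{\alpha e^{\ii f}})}{\cD(W_\alpha)} .
\end{equation}
On the other hand, the Cameron--Martin theorem gives
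$$
\E^\eps_\alpha\,e^{(\nabla\theta,X)}=e^{\|\nabla f\|_2^2/8\pi}\,\frac{Z^\eps(\alpha e^{\ii\rho_\eps*f})}{Z^\eps(\alpha)} .
$$
By dominated convergence $Q_\eps(\alpha e^{\ii\rho_\eps*f})-Q_\eps(\alpha)\to Q(\alpha,f)$. So by Proposition \ref{P:boson} this Laplace transform also converges to the right hand side of \eqref{eq:laplace}. Both transforms are bounded uniformly over $X$ supported in a unit ball with $\|X\|_{C^2}\le1$, which gives tightness.
\end{proof}

We record one more consequence, which takes care of the mass insertions.

\begin{cor}\label{C:mass}
Form the ratio \eqref{eq:G} from the partition functions $\E_0e^{M_\delta(m\lambda)}$, and from $Z^\eps(m\lambda)$, where $m$ is a constant. The two ratios have the same positive limit.
\end{cor}

\begin{proof}
By Propositions \ref{P:det} and \ref{P:boson}, the determinants contribute the same factor to both ratios. The means $\E_0M_\delta$ cancel. Of the quadratic terms $\frac12\Var_0M_\delta$ and $Q_\eps$, only the cross terms between $\zeta_i$ and $\zeta_j$ with $i<j$ remain. Their supports are disjoint. By Step 2 of the proof of Proposition \ref{P:det} and by \eqref{eq:kappa} respectively, both cross terms converge to $2m^2\iint\zeta_i(x)\zeta_j(y)/(4\pi^2|x-y|^2)\,dx\,dy$.
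\end{proof}

\section{Ultraviolet stability with scale-dependent stiffness}\label{S:stability}

\subsection{Statement}

Fix $\bar\nu<2$. A \textbf{profile} is a measurable function $a:(0,\infty)\to[0,\bar\nu]$. Given a profile, let $(\ph_t)_{0<t\le1}$ be the process of smooth fields on $\C$, with independent increments as $t$ decreases, such that
$$
\ph_r-\ph_t\quad\text{has covariance}\quad C^a_{r,t}(z)=\int_r^ta(u)\,c(z/u)\,\frac{du}u\qquad(r<t).
$$
The initial field $\ph_1$ has the gradient of a Gaussian field with covariance $C^a_{1,\infty}$, and an independent additive constant which is uniform modulo $2\pi$. Set
$$
N_t=\exp\Big(\int_t^1a(u)\frac{du}u\Big),\qquad \mu_t=t^2N_t .
$$
The running coupling $\mu_t$ is increasing, and
\begin{equation}\label{eq:mu}
\mu_r\le(r/t)^{2-\bar\nu}\mu_t\le r^{2-\bar\nu}\qquad(r\le t\le1).
\end{equation}
For $\lambda\ge0$ define
$$
Z_{a,\eps}(\lambda,X)=\E\exp\Big(2N_\eps\int\lambda\cos\ph_\eps+(\nabla\ph_\eps,X)\Big).
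$$
We write $\la\cdot\ra_\eps$ for expectation under the law of the whole process, reweighted by the integrand with $X=0$. The constant profile $a=\nu$ gives \eqref{eq:ZSG}.

\begin{prop}\label{P:stability}
There is $\sigma=\sigma(\bar\nu)>0$ such that for all small $\eps$ and all $\eps'\in[\eps/2,\eps]$,
$$
\log Z_{a,\eps}(\lambda,X)-\log Z_{a,\eps'}(\lambda,X)=\Phi(\lambda)+O(\eps^\sigma),
$$
uniformly over profiles $a$. Here $\Phi=\Phi_{a,\eps,\eps'}$ does not depend on $X$. It is a finite sum of multilinear forms in $\lambda$, whose kernels vanish unless all their arguments lie within distance $\eps^\sigma$ of one another.
\end{prop}

For small $\eps$ no term of $\Phi$ can involve two different functions $\zeta_j$, so $\Phi$ cancels in \eqref{eq:G}. Summing over dyadic scales, we deduce the following.

\begin{cor}\label{C:stability}
The generating function $\cG_{a,\eps}$ has a limit $\cG_a\in(0,\infty)$ as $\eps\to0$, and $\log\cG_{a,\eps}=\log\cG_a+O(\eps^\sigma)$ uniformly in $a$.
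\end{cor}

The only a priori information we use is Gaussian domination \cite{FP}.

\begin{lem}\label{L:domination}
If $Y$ is a real linear functional of the gradients and increments of $(\ph_t)$, then $\la e^Y\ra_\eps\le e^{\Var Y/2}$, where $\Var$ refers to the Gaussian law.
\end{lem}

\begin{proof}
By the Cameron--Martin theorem, $e^{-\Var Y/2}\la e^Y\ra_\eps$ is the partition function with $\ph_\eps$ shifted by a real function $f$, divided by the unshifted one. Expand both in powers of $\lambda\ge0$. The expectations $\E\prod_je^{\ii q_j\ph_\eps(x_j)}$ are nonnegative, and the shift multiplies them by $e^{\ii\sum q_jf(x_j)}$, which has modulus one.
\end{proof}

\subsection{Perturbation theory to finite order}

Write $P_{r,t}F(\ph)=\E F(\ph+\ph_r-\ph_t)$. Let $\xi_r$ be a Gaussian field with covariance $a(r)c(\cdot/r)$, and set
$$
\Gamma_r(F,F')(\ph)=\E\big[DF(\ph)(\xi_r)\,DF'(\ph)(\xi_r)\big],
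$$
where $DF(\ph)(\xi)$ is the derivative of $F$ in the direction $\xi$. For $y\in\C$ and $\eps\le t\le1$, define $v^1_t(y)=2N_t\lambda(y)\cos\ph(y)$ and, for $n\ge2$,
\begin{equation}\label{eq:recursion}
v^n_t(y)=\int_\eps^tP_{r,t}\,B^n_r(y)\,\frac{dr}r,\qquad
B^n_r(y)=\frac12\sum_{i+j=n}\int\Gamma_r\big(v^i_r(y),v^j_r(y')\big)\,dy' .
\end{equation}
Let $V^n_t=\int v^n_t(y)\,dy$. These are the Taylor coefficients of the effective potential at scale $t$.

By induction $v_t^n(y)$ has the following properties.
\begin{itemize}
\item It is even in $\ph$, and is a superposition of exponentials $e^{\ii\sum_{j\le n}q_j\ph(x_j)}$ with $q_j=\pm1$. In particular it extends to an entire function of complex $\ph$.
\item It is $n$-linear in $\lambda$, and depends on $\ph$ and $\lambda$ only in a ball $B(y,C_nt)$, because $c$ has compact support.
\item It is a sum of components of \emph{charge} $q$ with $|q|\le n$. Here $F$ has charge $q$ if $F(\ph+b)=e^{\ii qb}F(\ph)$ for constants $b$. The neutral component is even.
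\end{itemize}

For a functional $F$ of this kind, depending on $\ph$ in a ball $B(y,Ct)$, we write $F\prec_tb$ if the following holds. There is an exponent $N$ such that for every $A>0$, each charge component of $F$ satisfies
\begin{equation}\label{eq:prec}
|F(\ph)|\le C_A\,b\,(1+t\|\nabla\ph\|)^N\qquad\text{whenever}\quad|\im\ph(y)|+t\|\nabla\im\ph\|\le A ,
\end{equation}
after a constant has been subtracted from the neutral component. The norms are supremum norms on the ball. The constants $N$ and $C_A$ may depend on the order $n$, on $\bar\nu$ and on $\|\lambda\|_\infty$, but not on $a$, $y$, $t$ or $\eps$.

\begin{lem}\label{L:onestep}
Let $r\le t\le1$.
\begin{enumerate}
\item[(i)] If $F(y)\prec_rb$ and $F'(y')\prec_rb'$ for all $y'$, then $\int\Gamma_r(F(y),F'(y'))\,dy'\prec_rr^2bb'$, and no constant needs to be subtracted.
\item[(ii)] If $F\prec_rb$ and $F$ is even, then $P_{r,t}F\prec_t(r/t)^2(\mu_t/\mu_r)\,b$.
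\end{enumerate}
\end{lem}

\begin{proof}
(i) By Cauchy's estimate, on the set in \eqref{eq:prec},
\begin{equation}\label{eq:cauchy}
|DF(\ph)(\xi)|\le C\,b\,(1+r\|\nabla\ph\|)^N\big(|\xi(y)|+r\|\nabla\xi\|\big).
\end{equation}
For $\xi=\xi_r$ the last factor has bounded moments. The integrand in (i) vanishes unless $|y-y'|\le Cr$, and the claim follows.

(ii) Let $\psi=\ph_r-\ph_t$. On the ball of radius $Cr$ about $y$, the variable $r\|\nabla\psi\|$ has bounded moments. Also $|\nabla C^a_{r,t}|\le C/r$.

Suppose first that $F$ has charge $q\ne0$. Writing $F(\ph+\psi)=e^{\ii q\psi(y)}F(\ph+\psi-\psi(y))$ and completing the square, we get
$$
P_{r,t}F(\ph)=e^{-q^2C^a_{r,t}(0)/2}\;\E F\Big(\ph+\psi-\psi(y)+\ii q\big(C^a_{r,t}(\cdot-y)-C^a_{r,t}(0)\big)\Big).
$$
The argument of $F$ satisfies the condition in \eqref{eq:prec} at scale $r$, with a larger value of $A$. The prefactor is at most $N_t/N_r=(r/t)^2\mu_t/\mu_r$. This proves the claim for $q\ne0$.

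Suppose now that $F$ is neutral and even. After subtracting a constant, $G=P_{r,t}F$ satisfies \eqref{eq:prec} at scale $r$, with no condition on $\im\ph(y)$. The function $z\mapsto G(z\ph)$ is entire and even. It is bounded by $Cb$ for $|z|\le(r\|\nabla\ph\|)^{-1}$. By the Schwarz lemma,
$$
|G(\ph)-G(0)|\le C\,b\,(r\|\nabla\ph\|)^2\qquad\text{if }r\|\nabla\ph\|\le1 .
$$
If $r\|\nabla\ph\|>1$, then \eqref{eq:prec} bounds the same difference by $Cb(r\|\nabla\ph\|)^N$, where we may take $N\ge2$. In both cases it is at most $Cb(r/t)^2(1+t\|\nabla\ph\|)^N$. We conclude since $\mu_t\ge\mu_r$.
\end{proof}

Let $\tilde v^n_t$ be defined by \eqref{eq:recursion} with $\eps'$ in place of $\eps$.

\begin{lem}\label{L:pert}
For every $n\ge1$ and $\eps\le t\le1$,
$$
v_t^n\prec_tt^{-2}\mu_t^n,\qquad v^n_t-\tilde v^n_t\prec_tt^{-2}\mu_\eps\,\mu_t^{n-1}\log^n(1/\eps).
$$
The first bound also holds for $\tilde v^n_t$, for $\eps'\le t\le1$.
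\end{lem}

\begin{proof}
For $n=1$ the first bound is clear and the difference is zero. Let $n\ge2$. By induction and Lemma \ref{L:onestep}(i), $B^n_r\prec_rr^{-2}\mu_r^n$. By Lemma \ref{L:onestep}(ii), $P_{r,t}B^n_r\prec_tt^{-2}\mu_t\,\mu_r^{n-1}$. Integrating against $dr/r$ and using \eqref{eq:mu} gives the first bound.

For the difference, the scales $r\in[\eps',\eps]$ contribute $t^{-2}\mu_t\mu_\eps^{n-1}$, which is at most $t^{-2}\mu_\eps\mu_t^{n-1}$. For $r\ge\eps$, bilinearity and induction give $B^n_r-\tilde B^n_r\prec_rr^{-2}\mu_\eps\mu_r^{n-1}\log^{n-1}(1/\eps)$. After applying $P_{r,t}$ the bound becomes $t^{-2}\mu_\eps\mu_t\mu_r^{n-2}\log^{n-1}(1/\eps)$. The integral over $r$ costs at most one more logarithm.
\end{proof}

\subsection{Proof of Proposition \ref{P:stability}}

Choose $n_0$ with $(n_0+1)(2-\bar\nu)\ge3$, and let $V_t=\sum_{n\le n_0}V^n_t$. Let $N$ be an exponent which is valid in Lemmas \ref{L:onestep} and \ref{L:pert} up to order $2n_0$. Set
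$$
s=\eps^\gamma,\quad\gamma=\frac{2-\bar\nu}4,\qquad T=\eps^{-\varsigma},
$$
where $\varsigma>0$ is so small that $T^Ns$, $T^Ns^{2-\bar\nu}$ and $T^Ns^{-2}\eps^{2-\bar\nu}$ are all positive powers of $\eps$. The value of $\sigma>0$ may decrease from line to line.

\medskip\noindent\textbf{Step 1: change of measure.}
We run the process $\ph_t$ from $t=s$ down to $t=\eps$. Note that $V_\eps=2N_\eps\int\lambda\cos\ph$. By It\^o's formula and \eqref{eq:recursion},
\begin{equation}\label{eq:ito}
V_\eps(\ph_\eps)=V_s(\ph_s)+\mathcal M-\frac12[\mathcal M]+\int_\eps^s\cR_t(\ph_t)\frac{dt}t,\qquad
\cR_t=\frac12\sum_{\substack{i,j\le n_0\\ i+j>n_0}}\Gamma_t(V^i_t,V^j_t).
\end{equation}
Here $\mathcal M=\int DV_t(\ph_t)(d\ph_t)$, and $[\mathcal M]$ is its quadratic variation. For fixed $\eps$ the integrand is bounded. So $d\Q=e^{\mathcal M-[\mathcal M]/2}d\P$ defines a probability measure, under which $\ph_s$ keeps its law. By Girsanov's theorem, under $\Q$ the field $\ph_t-\ph_s$ is the sum of a process with the original Gaussian law, independent of $\ph_s$, and of the drift
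$$
\mathsf d_t(x)=\int_t^sa(r)\,DV_r(\ph_r)\Big(c\Big(\frac{\cdot-x}r\Big)\Big)\frac{dr}r .
$$

\medskip\noindent\textbf{Step 2: discarding large fields.}
With supremum norms on $D$, define
$$
\cA_0=\{s\|\nabla\ph_s\|\le T/2\},\qquad \cA=\cA_0\cap\{t\|\nabla\ph_t\|\le T\text{ for all }t\in[\eps,s]\}.
$$
Cover $D\times[\eps,s]$ by $O(\eps^{-3})$ cells, each of size $t$ in space and of size one in $\log t$. On each cell, Kolmogorov's criterion bounds every moment of $\sup t|\nabla\ph_t(x)|$ by a constant. This uses only moments of increments. By Lemma \ref{L:domination} it therefore holds under $\la\cdot\ra_\eps$ as well as under $\P$. Markov's inequality with a high enough moment gives
\begin{equation}\label{eq:good1}
\la1_\cA\ra_\eps=1-O(\eps).
\end{equation}

Next, suppose that $\cA_0$ holds. Until the first scale at which $t\|\nabla\ph_t\|$ reaches $T$, Lemma \ref{L:pert} and \eqref{eq:cauchy} give
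$$
t\|\nabla\mathsf d_t\|\le Ct\int_t^s\frac{T^N\mu_r}{r}\,\frac{dr}r\le CT^N\mu_s=o(1).
$$
So this can happen only if the Gaussian part of $\ph_t-\ph_s$ has gradient at least $T/4t$ somewhere. By the same moment bound,
\begin{equation}\label{eq:good2}
\Q(\cA\mid\ph_s)=1-O(\eps)\qquad\text{on }\cA_0 .
\end{equation}

\medskip\noindent\textbf{Step 3: the law of the coarse field.}
On $\cA$, Lemmas \ref{L:onestep}(i) and \ref{L:pert} give $|\cR_t|\le CT^Nt^{-2}\mu_t^{n_0+1}\le CT^Nt$. Hence the last term of \eqref{eq:ito} is $O(\eps^\sigma)$. Combining \eqref{eq:ito} with \eqref{eq:good2},
$$
\E\big[e^{V_\eps(\ph_\eps)}1_\cA\;\big|\;\ph_s\big]=e^{V_s(\ph_s)}\,1_{\cA_0}\,\big(1+O(\eps^\sigma)\big).
$$
Together with \eqref{eq:good1} this has two consequences. First,
\begin{equation}\label{eq:Zcoarse}
Z_{a,\eps}(\lambda,0)=\big(1+O(\eps^\sigma)\big)\,\E\big[e^{V_s(\ph_s)}1_{\cA_0}\big].
\end{equation}
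Second, the law of $\ph_s$ under $\la\cdot\ra_\eps$ is within $O(\eps^\sigma)$, in total variation, of the probability measure proportional to $e^{V_s}1_{\cA_0}d\P$. The same statements hold for the cutoff $\eps'$, with the same $s$ and $T$, and with $\tilde V_s$ in place of $V_s$.

\medskip\noindent\textbf{Step 4: comparison.}
Let $\Phi(\lambda)=V_s(0)-\tilde V_s(0)$. It is a sum of multilinear forms in $\lambda$ of range $O(s)$. By Lemma \ref{L:pert}, on $\cA_0$,
$$
|V_s-\tilde V_s-\Phi(\lambda)|\le CT^Ns^{-2}\mu_\eps\log^{n_0}(1/\eps)=O(\eps^\sigma).
$$
With \eqref{eq:Zcoarse}, this proves the proposition for $X=0$. It also shows that the laws of $\ph_s$ under $\la\cdot\ra_\eps$ and $\la\cdot\ra_{\eps'}$ are within $O(\eps^\sigma)$ in total variation.

It remains to include $X$. By Lemma \ref{L:domination}, under $\la\cdot\ra_\eps$ the variables $(\nabla\ph_\eps,X)$ and $(\nabla\ph_s,X)$ have bounded exponential moments, and their difference is $O(s)$ in $L^2$. The same holds for $\eps'$. By the Cauchy--Schwarz inequality,
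$$
\la e^{(\nabla\ph_\eps,X)}\ra_\eps-\la e^{(\nabla\ph_{\eps'},X)}\ra_{\eps'}=O(\eps^\sigma).
$$
Both terms are at least one, by the symmetry $\ph\mapsto-\ph$, so we may take logarithms. \qed

\section{Proof of the Coleman correspondence}\label{S:proof}

\subsection{The Thirring model as a two-scale sine-Gordon model}

Set $\bar\nu=\max(1,\nu)<2$, and consider the profile
$$
a_\ell=1_{(0,\ell)}+\nu\,1_{[\ell,\infty)} .
$$
For $\eps<\ell$ the field $\ph_\eps$ has covariance $C_{\eps,\infty}+(\nu-1)C_{\ell,\infty}$, and $N_\eps=\ell^{1-\nu}/\eps$. So $2N_\eps\int\lambda\cos\ph$ is the exponent in \eqref{eq:SG4pi} for $\alpha=m_\ell\lambda$. This is the reason for the definition of $m_\ell$.

\begin{prop}\label{P:twoscale}
For every $\ell\in(0,1)$ the limit $\cG^{\rm Th}_\ell$ exists and is equal to $\cG_{a_\ell}$.
\end{prop}

\begin{proof}
\emph{Step 1: the tilted Gaussian law.} Let $F_R=\exp(-\frac g2H_{\ell,R})$, and let $\P^R$ be the law of $\theta$ reweighted by $F_R$. The field $\nabla\theta$ is a white noise of variance $4\pi$ on the space of square integrable gradient fields. On that space let $B_R$ be the trace class operator with quadratic form $\int_{B(0,R)}|\eta_\ell*\cdot|^2$. Then $\P^R$ is Gaussian, and under it $\nabla\theta$ has covariance $4\pi(1+(g/\pi)B_R)^{-1}$.

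As $R\to\infty$, $B_R$ increases strongly to the Fourier multiplier $\hat\eta(\ell k)^2\le1$. Write the covariance of $\theta$ under $\P^R$ as $C_{0,\infty}+\Delta_R$. By \eqref{eq:eta} and the monotonicity of the inverse, $\Delta_R$ lies between $0$ and $(\nu-1)C_{\ell,\infty}$ as a quadratic form, and converges to the latter.

Fix $t<\ell$, smaller than the distances between the supports of the $\zeta_j$, and small enough for Lemma \ref{L:mayer} to apply to all the masses in \eqref{eq:G}. Under $\P^R$ the field $\theta_\eps$ has covariance $C_{\eps,t}+K^{\eps,R}$, where
$$
K^{\eps,R}=C_{t,\infty}+\rho_\eps*\Delta_R*\rho_\eps,\qquad 0\le K^{\eps,R}\le2C_{t,\infty}.
$$
The two inequalities hold because $|\nu-1|<1$, $0\le\hat\rho\le1$ and $C_{\ell,\infty}\le C_{t,\infty}$. Let $\psi^{\eps,R}$ be a Gaussian field with covariance $K^{\eps,R}$ and uniform additive constant. By the upper bound, these fields are tight in $C^1(D)$ with uniform Gaussian tails.

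The Cameron--Martin theorem and Lemma \ref{L:mayer} give
\begin{equation}\label{eq:tilted}
\E^R\,e^{V^\eps(\theta_\eps)+(\nabla\theta,X)}=\exp\Big(E_{\eps,t}+\tfrac12\Var^R(\nabla\theta,X)\Big)\;\E\exp U^\eps_t\big(\psi^{\eps,R}+\rho_\eps*f^R\big),
\end{equation}
where $f^R(x)=\Cov^R(\theta(x),(\nabla\theta,X))$. The bound on $\Delta_R$ shows that $f^R$ is bounded in $C^2(D)$ modulo constants, so that it converges in $C^1(D)$.

The factor $e^{E_{\eps,t}}$ has range $t$, so it cancels in \eqref{eq:G}. Since $U^\eps_t$ converges and has at most linear growth, the remaining factors converge as $\eps\to0$ and then $R\to\infty$. The limit is the same expression with $U_t$ in place of $U^\eps_t$, and with $(\nu-1)C_{\ell,\infty}$ in place of $\Delta_R$.

Now apply the Cameron--Martin theorem and Lemma \ref{L:mayer} to $Z_{a_\ell,\eps}$, and let $\eps\to0$. Apart from $e^{E_{\eps,t}}$, this gives exactly the same limit. Hence the ratio \eqref{eq:G} formed from \eqref{eq:tilted} tends to $\cG_{a_\ell}$ as $\eps\to0$ and then $R\to\infty$.

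\emph{Step 2: back to dimers.} With $\alpha=m_\ell\lambda$ we have
$$
Z^{\rm dim}(\lambda,X)=\E_0\big[e^{M_\delta(\alpha)}\big]\;\E^\delta_\alpha\Big[e^{-\frac g2(H_{\ell,R}\wedge L)}\,e^{(\nabla\theta^\delta,X)}\Big].
$$
By Theorem \ref{T:free}, applied also with $2X$ for uniform integrability, the second factor converges as $\delta\to0$ to the corresponding expectation under $\P_\alpha$. By monotone convergence this tends to $\E_\alpha[F_R\,e^{(\nabla\theta,X)}]$ as $L\to\infty$. We claim that
\begin{equation}\label{eq:UI}
\E_\alpha\big[F_R\,e^{(\nabla\theta,X)}\big]=\lim_{\eps\to0}\E^\eps_\alpha\big[F_R\,e^{(\nabla\theta,X)}\big].
\end{equation}
By Theorem \ref{T:free} we only need uniform integrability. If $g\ge0$ then $F_R\le1$ and this is clear. If $g<0$, take $p>1$ with $pg>-\pi/2$. Tilting by $F_R^p$ again adds to the covariance a form lying between $0$ and a multiple of $C_{\ell,\infty}$. So \eqref{eq:tilted} applies with this tilt and with $pX$. It shows that $\E^\eps_\alpha[F_R^p\,e^{p(\nabla\theta,X)}]$ is bounded in $\eps$, the factor $e^{E_{\eps,t}}$ being cancelled by the normalisation of $\P^\eps_\alpha$. This proves \eqref{eq:UI}.

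By Corollary \ref{C:mass}, the factors $\E_0e^{M_\delta(\alpha)}$ contribute to \eqref{eq:G} the same limit as the factors $Z^\eps(\alpha)$. Finally,
$$
Z^\eps(\alpha)\,\E^\eps_\alpha\big[F_R\,e^{(\nabla\theta,X)}\big]=\E[F_R]\;\E^R\,e^{V^\eps(\theta_\eps)+(\nabla\theta,X)},
$$
and $\E[F_R]$ cancels in \eqref{eq:G}. So $\lim_L\lim_\delta\cG^{\rm dim}$ is the limit as $\eps\to0$ of the ratio formed from \eqref{eq:tilted}. Step 1 completes the proof.
\end{proof}

\subsection{Removing the remaining cutoffs}

\begin{proof}[Proof of Theorem \ref{T:coleman}]
Corollary \ref{C:stability}, applied to the constant profile $\nu$, shows that $\cG^{\rm SG}$ exists and that $\log\cG^{\rm SG}_\ell=\log\cG^{\rm SG}+O(\ell^\sigma)$. The profile $a_\ell$ equals $\nu$ on $[\ell,\infty)$, so $\cG_{a_\ell,\ell}=\cG^{\rm SG}_\ell$. Corollary \ref{C:stability} is uniform in the profile, so we may also apply it to $a_\ell$ with $\eps=\ell$. With Proposition \ref{P:twoscale} this gives
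$$
\log\cG^{\rm Th}_\ell=\log\cG_{a_\ell}=\log\cG_{a_\ell,\ell}+O(\ell^\sigma)=\log\cG^{\rm SG}+O(\ell^\sigma).
$$

For $k=0$ the generating function is the Laplace transform of the gradient field. It converges for all real multiples of $X$, so finite-dimensional distributions and moments converge. The limits in $\delta$ and $L$ hold in law in $\cH$ by Step 2 above. For the limits in $R$ and $\ell$, the argument of Lemma \ref{L:domination} bounds the Laplace transform by that of a free field with covariance $2C_{0,\infty}$, which gives tightness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:plane}]
We use Ginibre's inequality \cite{Ginibre}, as in \cite{FP}. For the regularised sine-Gordon measure with $\lambda\ge0$ and $Y=(\nabla\theta^\beta_\eps,X)$, it states that $\cos Y$ and $\cos\theta^\beta_\eps(x)$ have nonnegative covariance. (Take two independent copies and pass to their half-sum and half-difference. Expanding the exponential writes the covariance as a sum of squares.)

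Hence the characteristic function $\la\cos Y\ra_\eps$ is nondecreasing in the function $\lambda$, and the same is true under $\P^{\rm SG}_{\beta,\lambda}$. So along any sequence $\lambda_n$ as in the statement, it converges to its supremum over all $\lambda\in C^\infty_c$ with $0\le\lambda\le\lambda_0$. This supremum is Euclidean invariant. Lemma \ref{L:domination} gives tightness, which proves the first assertion. Convergence in law on $\cH$ is metrisable, so the second assertion follows from Theorem \ref{T:coleman} by a diagonal argument.
\end{proof}

\end{document}
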